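\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\CA}{\mathcal A}
\newcommand{\CS}{\mathcal S}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\sB}{\mathscr B}
\newcommand{\sF}{\mathscr F}
\newcommand{\FEt}{\operatorname{F\acute Et}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\der}{{\rm der}}
\newcommand{\tor}{{\rm tor}}

\begin{document}

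\title{A Lefschetz theorem for supersingular and basic loci of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the special fiber of a Shimura variety of Hodge type with $\BQ$-simple adjoint group, at an odd prime of hyperspecial level. We prove that the inclusion of the basic locus in $X$ is $r$-connected, where $r$ is given by the $p$-adic ranks of the factors of the group that uniformizes this locus. In the Siegel case, the supersingular locus $\CS_{g,n}$ has the same $\ell$-adic cohomology as $\CA_{g,n}$ in degrees less than $\lfloor g/2\rfloor$, and the same \'etale fundamental group if $g\geq 4$. Both bounds are optimal. This determines the stable cohomology of the supersingular locus: it is the polynomial ring on the odd Chern classes of the Hodge bundle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The special fiber of a Shimura variety has a unique closed Newton stratum, the basic locus. For the moduli space $\CA_g$ of principally polarized abelian varieties, it is the supersingular locus $\CS_g$. Rapoport and Zink \cite{RZ} showed that basic loci of PEL type are quotients of moduli spaces of $p$-divisible groups by $p$-arithmetic groups, and most of what is known about them comes from this uniformization.

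Dimensions and components are well understood. Li and Oort \cite{LO} proved that $\dim\CS_g=\lfloor g^2/4\rfloor$ and counted the irreducible components; see Zhou--Zhu \cite{ZZ} for general groups. The locus $\CS_g$ is connected for $g\geq2$ by work of Ekedahl and Oort \cite{O1}, and Chen--Kisin--Viehmann \cite{CKV} determined the connected components of the uniformizing spaces.

The next problem is to determine the fundamental group and the individual cohomology groups. So far this has required an explicit description of the locus. Such descriptions exist for small $g$, starting with Katsura--Oort \cite{KO}, and in the fully Hodge--Newton decomposable cases, where the basic locus is a union of Deligne--Lusztig varieties; see Vollaard--Wedhorn \cite{VW} and G\"ortz--He--Nie \cite{GHN}. For certain unitary groups, Kret \cite{Kr} computed the alternating sum of the cohomology by the trace formula. For general $g$, it is not known how the components of $\CS_g$ meet. Its codimension is about $g^2/4$, and the classical Lefschetz theorems do not apply to it.

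We show that a Lefschetz theorem nevertheless holds, and that it needs no description of the basic locus at all. Its range is governed by the dimension of a Bruhat--Tits building. In the Siegel case we find the exact range.

\subsection{Main Results}\label{sub-main}
Let $(G,\mathfrak X)$ be a Shimura datum of Hodge type such that $G^\ad$ is $\BQ$-simple. Let $p>2$ be a prime and let $K=K_pK^p$, with $K_p$ hyperspecial and $K^p$ sufficiently small. Denote by $X$ the special fiber over $k=\overline\BF_p$ of the integral canonical model \cite{Kis}, and by $Z\subset X$ the basic locus.

Let $J$ be the inner form of $G_{\BQ_p}$ attached to the basic element of $B(G,\mu)$. Write $G^\ad_{\BQ_p}=\prod_iG_i$ as a product of $\BQ_p$-simple groups, and write $J^\ad=\prod_iJ_i$ and $\mu^\ad=(\mu_i)_i$ accordingly. Set
\[
r:=\min\{\operatorname{rank}_{\BQ_p}J_i\mid \mu_i\neq1\}.
\]

\begin{defn}\label{def-conn}
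Let $m\geq0$. A closed immersion $Y'\subset Y$ of $k$-schemes of finite type is \emph{$m$-connected} if the following hold.
\begin{itemize}
\item[(C1)] For every locally constant sheaf $L$ on $Y$ of finite abelian groups of order prime to $p$, the map $H^i(Y,L)\to H^i(Y',L)$ is bijective for $i<m$ and injective for $i=m$.
\item[(C2)] If $m\geq2$, the restriction of finite \'etale covers $\FEt(Y)\to\FEt(Y')$ is an equivalence.
\end{itemize}
\end{defn}

Condition (C2) includes covers of degree divisible by $p$.

\begin{thm}[Theorem \ref{thm-main}]\label{intro-main}
The inclusion $Z\subset X$ is $r$-connected.
\end{thm}

For $n\geq3$ prime to $p$, let $\CA_{g,n}$ be the connected moduli space over $k$ of principally polarized abelian varieties of dimension $g$ with symplectic level $n$ structure. Let $\CS_{g,n}$ be its supersingular locus. Here $J$ is a quaternionic unitary similitude group and $r=\lfloor g/2\rfloor$.

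\begin{thm}\label{intro-siegel}
Let $g\geq2$, and let $\ell\neq p$ be a prime.
\begin{enumerate}
\item The map $H^i(\CA_{g,n},\BZ_\ell)\to H^i(\CS_{g,n},\BZ_\ell)$ is bijective for $i<\lfloor g/2\rfloor$ and injective for $i=\lfloor g/2\rfloor$. If $g\geq4$, then $\pi_1(\CS_{g,n})\to\pi_1(\CA_{g,n})$ is an isomorphism.
\item \textup{(Theorem \ref{thm-sharp})} For all large $n$, the restriction map in degree $\lfloor g/2\rfloor$ is not surjective, even with $\BQ_\ell$-coefficients. In particular, the assertion on $\pi_1$ fails for $g=2,3$.
\end{enumerate}
\end{thm}

Part (1) is a special case of Theorem \ref{intro-main}.

\begin{remark}
For a unitary group of signature $(a,b)$ over an imaginary quadratic field in which $p$ splits, one has $r=\gcd(a,b)-1$. We prove that $r$ is optimal only in the Siegel case.
\end{remark}

\subsection{Outline of the proof}
We work with the complement of $Z$. When $Z$ is a union of Ekedahl--Oort strata, one can remove the other strata one at a time, using the Hasse invariants of Boxer \cite{Box} and Goldring--Koskivirta \cite{GK}. In general $Z$ cuts through these strata; this happens for $\CS_g$ as soon as $g\geq3$. We use Oort's foliation by central leaves \cite{O2} instead. Suppose first that $X$ is proper. There are three steps.
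\begin{itemize}
\item[(a)] Removing a family of smooth affine varieties of dimension greater than $m$ from a proper scheme gives an $m$-connected inclusion, however singular the base of the family is (\S\ref{sec-conn}).
\item[(b)] The complement of $Z$ is a finite union of families of central leaves, and these leaves are smooth and affine (\S\ref{sec-leaves}).
\item[(c)] Every non-basic leaf has dimension greater than $r$ (Proposition \ref{prop-dim}).
\end{itemize}
The affineness in (b) is proved by an argument of Caraiani--Scholze \cite{CS2}. The use of Artin vanishing on affine strata and leaves goes back to Boyer \cite{Boy} and to \cite{CS1,CS2}, where it serves to prove vanishing theorems for the Shimura variety itself. Step (c) rests on He's straight elements \cite{He}.

If $X$ is not proper, these steps apply inside the locus $V$ of minimal $p$-rank, which is proper. To pass from $V$ to $X$, we show in \S\ref{sec-boundary} that the Ekedahl--Oort strata of dimension at most $r$ form a set-theoretic complete intersection in the minimal compactification, and we compare both $V$ and $X$ with it. In \S\ref{sec-sharp} we prove optimality by finding the top cohomology of a quotient of the building of $J$ inside the cohomology of $\CS_{g,n}$.

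\subsection{Applications}
In degrees less than $r$, the cohomology of $Z$ is pure and agrees with the Betti cohomology of the complex Shimura variety (Corollary \ref{cor-betti}). In the Siegel case this gives the following. Let $\Gamma_g(n)\subset\Sp_{2g}(\BZ)$ be the principal congruence subgroup, and let $\lambda_j$ be the $j$-th Chern class of the Hodge bundle, of degree $2j$.

\begin{thm}[Corollary \ref{cor-stable}]
In degrees less than $\lfloor g/2\rfloor$ there are isomorphisms
\[
H^*(\CS_{g,n},\BZ_\ell)\simeq H^*(\Gamma_g(n),\BZ_\ell),\qquad
H^*(\CS_{g,n},\BQ_\ell)\simeq\BQ_\ell[\lambda_1,\lambda_3,\lambda_5,\dots].
\]
\end{thm}

\subsection{Notation}
Cohomology and fundamental groups are \'etale, and Tate twists are omitted. Locally closed subsets carry the reduced structure. We put $d=\dim X$. For $b\in B(G,\mu)$, we write $X^b$ for the Newton stratum and set $d(b):=\langle2\rho,\nu_b\rangle$, where $\nu_b$ is the dominant Newton point and $2\rho$ is the sum of the positive roots.

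By Zarhin's trick, we may choose a Hodge embedding $G\subset\operatorname{GSp}(H)$ that induces a finite morphism $\iota\colon X\to\CA$. Here $\CA$ is a Siegel moduli space over $k$ of principally polarized abelian varieties, of dimension $g$, with level prime to $p$. We write $\CA^*$ for its minimal compactification, $A\to X$ for the pullback of the universal abelian scheme, and $\omega$ for the Hodge line bundle.

\section{Connectivity of closed immersions}\label{sec-conn}

\subsection{Formal properties}
Definition \ref{def-conn} is insensitive to nilpotents. The next lemma is immediate.

\begin{lemma}\label{lem-23}
Let $Y''\subset Y'\subset Y$ be closed immersions, and suppose that $Y''\subset Y'$ is $m$-connected. Then $Y'\subset Y$ is $m$-connected if and only if $Y''\subset Y$ is.
\end{lemma}

If (C1) holds with $m\geq1$, then $\FEt(Y)\to\FEt(Y')$ is fully faithful. Indeed, for a finite \'etale map $e\colon E\to Y$, condition (C1) for $e_*\BZ/\ell$ gives $\pi_0(E|_{Y'})=\pi_0(E)$. Hence $E$ and $E|_{Y'}$ have the same sections, and we apply this to the scheme of morphisms between two covers.

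\begin{lemma}\label{lem-modif}
Let $Y'\subset Y$ be closed, and let $q\colon\widetilde Y\to Y$ be a proper morphism that is an isomorphism over $Y\setminus Y'$. Put $\widetilde Y'=q^{-1}(Y')$. If $\FEt(\widetilde Y)\to\FEt(\widetilde Y')$ is an equivalence, then so is $\FEt(Y)\to\FEt(Y')$.
\end{lemma}

\begin{proof}
Finite \'etale covers descend along the proper surjection $\widetilde Y\sqcup Y'\to Y$ by \cite[IX, 4.12]{SGA1}. The scheme $\widetilde Y\times_Y\widetilde Y$ is the union of two closed subsets, the diagonal and $\widetilde Y'\times_{Y'}\widetilde Y'$. Descent therefore gives
\[
\FEt(Y)\simeq\FEt(\widetilde Y)\times_{\FEt(\widetilde Y')}\FEt(Y'),
\]
and the lemma follows.
\end{proof}

\subsection{Families of affine varieties}

\begin{lemma}\label{lem-affine}
Let $Y$ be proper over $k$, and let $Y'\subset Y$ be closed. Suppose that $U=Y\setminus Y'$ is smooth and affine, with all components of dimension at least $3$. Then $\FEt(Y)\to\FEt(Y')$ is an equivalence.
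\end{lemma}

\begin{proof}
Consider the closure of a connected component of $U$. By Goodman's theorem \cite[II, 6.1]{Har}, it has a blow-up, centered in the boundary, on which the boundary is the support of an ample divisor. Let $\widetilde Y$ be the disjoint union of these blow-ups. By Lemma \ref{lem-modif}, we may replace $Y$ by $\widetilde Y$. The assertion is then Grothendieck's Lefschetz theorem for an ample divisor whose complement is regular of dimension at least $3$; see \cite[Section 0ELB]{Stacks}.
\end{proof}

\begin{prop}\label{prop-family}
Let $Y$ be proper over $k$, let $Y'\subset Y$ be closed, and put $U=Y\setminus Y'$. Let $f\colon U\to T$ be a morphism to an affine $k$-scheme of finite type. Suppose that for each $t\in T(k)$ the reduced fiber $U_t$ is smooth and affine, with all components of dimension greater than $m$. Then $Y'\subset Y$ is $m$-connected.
\end{prop}

\begin{proof}
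We may assume that $Y$ is reduced. Let $L$ be as in (C1). Artin vanishing and Poincar\'e duality give $H^i_c(U_t,L)=0$ for $i\leq m$. Thus $R^if_!L=0$ for $i\leq m$, and the Leray spectral sequence gives $H^i_c(U,L)=0$ for $i\leq m$. Now (C1) follows from the exact sequence
\[
H^i_c(U,L)\to H^i(Y,L)\to H^i(Y',L)\to H^{i+1}_c(U,L).
\]

Suppose that $m\geq2$. Choose a compactification $\overline T$ of $T$. By Lemma \ref{lem-modif}, we may replace $Y$ by the closure of the graph of $f$ in $Y\times\overline T$. Then $f$ extends to a proper morphism $Y\to\overline T$. For $t\in\overline T(k)$, the complement $Y_t\setminus Y'_t$ is $U_t$ or is empty. By Lemma \ref{lem-affine},
\begin{equation}\label{eq-fiber}
\FEt(Y_t)\simeq\FEt(Y'_t).
\end{equation}

Let $T_1\to\overline T$ be \'etale, and consider two finite \'etale covers of $Y_{T_1}$. The morphisms between them form a locally constant sheaf of finite sets. Compare its direct image on $T_1$ with that of its restriction to $Y'_{T_1}$. By proper base change and \eqref{eq-fiber}, the two have the same stalks at closed points, so they agree. Hence $\FEt(Y_{T_1})\to\FEt(Y'_{T_1})$ is fully faithful.

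Now let $E'$ be a finite \'etale cover of $Y'$, and let $t\in\overline T(k)$. A proper scheme over a henselian local ring has the same finite \'etale covers as its closed fiber. So \eqref{eq-fiber} shows that $E'$ extends to $Y$ over the henselization of $\overline T$ at $t$, and hence over an \'etale neighborhood of $t$. These neighborhoods cover $\overline T$. By the full faithfulness just proved, the local extensions carry a descent datum. They descend to a cover of $Y$ that extends $E'$.
\end{proof}

\section{Central leaves}\label{sec-leaves}

The central leaf of $x\in X(k)$ is the set of points at which the $p$-divisible group, with its crystalline tensors, is isomorphic to the one at $x$. We recall the following results of Oort \cite{O2}, extended to Hodge type by Hamacher \cite{Ham} and Kim \cite{Kim}.

\begin{thm}\label{thm-leaves}
\begin{enumerate}
\item The central leaf of $x\in X^b(k)$ is a closed subvariety of $X^b$. It is smooth of pure dimension $d(b)$, and it lies in one Ekedahl--Oort stratum.
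\item The set $O(x)=\{y\in X(k)\mid A_y[p^\infty]\simeq A_x[p^\infty]\}$ is locally closed. It is a finite union of central leaves, each open and closed in $O(x)$.
\item There is an integer $N$, depending only on $g$, such that $A_y[p^N]\simeq A_x[p^N]$ implies $y\in O(x)$.
\end{enumerate}
\end{thm}

\subsection{The dimension of a non-basic leaf}

\begin{prop}\label{prop-dim}
If $b\in B(G,\mu)$ is not basic, then $d(b)\geq r+1$.
\end{prop}

\begin{proof}
The number $d(b)$ is a sum of non-negative terms, one for each $G_i$. The Newton point of $b$ is nontrivial in some $G_i$, and this forces $\mu_i\neq1$. So we may assume that $G$ is an unramified, adjoint, $\BQ_p$-simple group, and it suffices to prove $d(b)>\operatorname{rank}_{\BQ_p}J$.

Let $\widetilde W=W_{\rm aff}\rtimes\Omega$ be the Iwahori--Weyl group, with set of simple reflections $\widetilde S$ and Frobenius $\sigma$. By \cite[\S3]{He}, the class $b$ is represented by a $\sigma$-straight element $w\in\widetilde W$, that is, by an element of length $d(b)$. Write $w=w'\tau$ with $w'\in W_{\rm aff}$ and $\tau\in\Omega$. Then $\tau$ represents the basic class with the same Kottwitz invariant as $b$. The relative local Dynkin diagram of $J$ therefore has one vertex for each orbit of $\theta=\operatorname{Ad}(\tau)\circ\sigma$ on $\widetilde S$. So there are $\operatorname{rank}_{\BQ_p}J+1$ orbits.

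Suppose that $d(b)\leq\operatorname{rank}_{\BQ_p}J$. Then a reduced expression for $w'$ misses some orbit; let $S'\subset\widetilde S$ be the complement of this orbit. Since $G$ is $\BQ_p$-simple, $\theta$ permutes the connected components of the affine Dynkin diagram transitively. Thus $S'$ contains no component, and it generates a finite $\theta$-stable group $W_{S'}$. We have
\[
(w\sigma)^j\in W_{S'}(\tau\sigma)^j\qquad(j\geq1),
\]
and $\tau\sigma$ acts with finite order on the apartment. Hence $w\sigma$ also acts with finite order. This means that $\nu_b=0$, contrary to the hypothesis.
\end{proof}

\subsection{Affineness}
The following proof adapts the argument of \cite[\S3]{CS2}.

\begin{prop}\label{prop-affine}
Let $V\subset X$ be a closed subvariety that is proper over $k$. Every central leaf $C$ contained in $V$ is affine.
\end{prop}

\begin{proof}
The image $\iota(C)$ lies in a central leaf $C_1$ of $\CA$. By Theorem \ref{thm-leaves}(2), $C$ is closed in $\iota^{-1}(C_1)$, so $C\to C_1$ is finite. We use three facts about $\CA$.
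\begin{itemize}
\item The Newton stratum of $C_1$ contains a central leaf $C_2$ that is an Ekedahl--Oort stratum \cite{O2,O3}.
\item There is an affine locally closed subvariety $C_2^*\subset\CA^*$ with $C_2^*\cap\CA=C_2$ \cite{Box,GK}.
\item The perfect Igusa variety $\mathrm{Ig}$ of this Newton stratum has integral surjective morphisms to $C_1$ and to $C_2$, and the two pullbacks of the universal abelian scheme are isogenous \cite[\S4.3]{CS1}.
\end{itemize}
Put $\mathrm{Ig}_C=\mathrm{Ig}\times_{C_1}C$. The morphism $\mathrm{Ig}_C\to C_2$ is integral, so its image $D$ is closed in $C_2$.

We claim that $D$ is closed in $C_2^*$. Take a point of $D$ over the fraction field of a discrete valuation ring containing $k$. After a finite extension, its abelian variety is isogenous to the one at a point of $V$. Since $V$ is proper, this abelian variety has potentially good reduction. So the point does not specialize to the boundary of $\CA^*$, and the claim follows.

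Consequently $\mathrm{Ig}_C\to C_2^*$ is an affine morphism, and $\mathrm{Ig}_C$ is affine. As $\mathrm{Ig}_C\to C$ is integral and surjective, $C$ is affine by Chevalley's theorem \cite[Tag 05YU]{Stacks}.
\end{proof}

\subsection{Proper unions of Newton strata}

\begin{thm}\label{thm-proper}
Let $W\subset V\subset X$ be closed unions of Newton strata, with $V$ proper over $k$. Suppose that $d(b)>m$ for every non-empty stratum $X^b\subset V\setminus W$. Then $W\subset V$ is $m$-connected.
\end{thm}

\begin{proof}
Take $N$ as in Theorem \ref{thm-leaves}(3), and put $e=p^{2gN}$. Let $R$ be the affine variety of commutative and cocommutative Hopf algebra structures on $k^e$. The orbits of $\GL_e$ on $R$ are the isomorphism classes of commutative group schemes of order $e$.

By Rosenlicht's theorem on generic quotients and noetherian induction, there are closed invariant subsets
\[
R=R_0\supset R_1\supset\dots\supset R_s=\emptyset
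\]
and invariant morphisms $R_j\setminus R_{j+1}\to T_j$ to affine varieties, whose non-empty fibers over $k$-points are single orbits.

Zariski locally on $V$, the group scheme $A[p^N]$ defines a morphism to $R$, unique up to the action of $\GL_e$. So the preimages of the $R_j$ glue to closed subsets $V_j\subset V$, and we obtain morphisms $V_j\setminus V_{j+1}\to T_j$. Their non-empty fibers over $k$-points are of the form $O(x)\cap V$.

Put $W_j=W\cup V_j$. Then $W_0=V$ and $W_s=W$. The non-empty fibers of
\[
W_j\setminus W_{j+1}\longrightarrow T_j
\]
are of the form $O(x)\cap(V\setminus W)$. By Theorem \ref{thm-leaves}, such a fiber is a finite disjoint union of central leaves, each smooth of dimension greater than $m$. These leaves are affine by Proposition \ref{prop-affine}. Proposition \ref{prop-family} shows that $W_{j+1}\subset W_j$ is $m$-connected, and we conclude by Lemma \ref{lem-23}.
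\end{proof}

Together with Proposition \ref{prop-dim}, this proves Theorem \ref{intro-main} when $X$ is proper.

\section{The non-proper case}\label{sec-boundary}

The locus $Z$ meets every connected component of $X$. Indeed, it is non-empty \cite{KMS}, and $G(\mathbb A_f^p)$ acts transitively on the connected components of the prime-to-$p$ tower \cite[\S2.2]{Kis}. This proves Theorem \ref{intro-main} when $r=0$.

Until Theorem \ref{thm-main}, we assume that $r\geq1$ and that $X$ is not proper. By \cite{MP}, the group $G^\ad$ is then isotropic over $\BQ$. Being $\BQ$-simple, it has no compact real factor. So $\mu$ is nontrivial in every simple factor of $G^\ad_\BC$.

\subsection{The locus of minimal \texorpdfstring{$p$}{p}-rank}

\begin{lemma}\label{lem-V}
There is a closed subvariety $V\subset X$, proper over $k$ and containing $Z$, which is both a union of Newton strata and a union of Ekedahl--Oort strata.
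\end{lemma}

\begin{proof}
Write $H=H_0\oplus H_1$ as a representation of $G$, where $H_0$ is the space of $G^\der$-invariants. Up to isogeny, this gives a decomposition $A_0\times A_1$ of the abelian scheme over the integral model. The group $G$ acts on $H_0$ through a torus. So $A_0$ has complex multiplication, and its Newton polygon is constant on $X$.

Let $V$ be the closed locus where $A_1$ has $p$-rank zero. It is defined by a condition on the $p$-rank of $A$, so it is a union of strata of both kinds. Over a discretely valued field containing $k$, an abelian variety has potentially good reduction if it has $p$-rank zero or complex multiplication. Since $\iota$ is finite, the valuative criterion shows that $V$ is proper.

Let $H'$ be an irreducible summand of $H_1\otimes\BQ_p$. The group $G^\der$ acts nontrivially on $H'$, so both weights $0$ and $1$ of $\mu$ occur in $H'$. The basic Newton point is central. It therefore has a single slope on $H'$, the average of the weights of $\mu$, and this lies strictly between $0$ and $1$. Thus $Z\subset V$.
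\end{proof}

\subsection{A complete intersection}
The Ekedahl--Oort strata are the fibers of a smooth morphism $\zeta$ from $X$ to the stack of $G$-zips of type $\mu$. A stratum of length $m$ is smooth of pure dimension $m$, and its boundary is a union of strata of smaller length \cite{Zha}. Let $Y_m\subset X$ be the closed union of the strata of length at most $m$. Then $Y_d=X$, and $Y_m\setminus Y_{m-1}$ is smooth of pure dimension $m$.

By Theorem \ref{thm-leaves}(1) and Proposition \ref{prop-dim}, we have
\begin{equation}\label{eq-incl}
Y_r\subset Z\subset V.
\end{equation}
In particular, $Y_r$ is proper and $r<d$.

Let $\pi\colon X^\tor\to X^*$ be the morphism from a toroidal compactification to the minimal compactification. It is proper and surjective with geometrically connected fibers, and it is an isomorphism over $X$. A power of $\omega$ descends to an ample line bundle on $X^*$ \cite{MP}. We use two results of Goldring--Koskivirta \cite[\S I.2]{GK}.
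\begin{itemize}
\item For $m\geq1$, the reduced substack of $G$-zips of length at most $m$ carries a section $h_m$ of a positive power of $\omega$ whose zero set is the substack of length less than $m$. These are the length Hasse invariants.
\item The morphism $\zeta$ extends to $X^\tor$, compatibly with $\omega$.
\end{itemize}

\begin{lemma}\label{lem-sections}
There are an ample line bundle on $X^*$ and global sections $s_1,\dots,s_d$ of it such that the zero set of $s_m$ on $Y_m$ is $Y_{m-1}$.
\end{lemma}

\begin{proof}
Let $Y_m^\tor\subset X^\tor$ be the locus of length at most $m$. We claim that it is a union of fibers of $\pi$. This is clear for $m=d$. Suppose that it holds for $m$. The fibers of $\pi$ are connected and proper, and a power of $\omega$ is trivial on them. So on each fiber in $Y_m^\tor$, the section $h_m$ vanishes everywhere or nowhere. This proves the claim for $m-1$.

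It follows that the finite part of the Stein factorization of $Y_m^\tor\to\pi(Y_m^\tor)$ is radicial. Hence a power of $h_m$ descends to $\pi(Y_m^\tor)$. By ampleness, a further power extends to $X^*$. Taking powers once more, we can make all these sections lie in one line bundle.
\end{proof}

\begin{corollary}\label{cor-YV}
The inclusion $Y_r\subset V$ is $r$-connected.
\end{corollary}

\begin{proof}
Let $m>r$. The complement of $Y_{m-1}\cap V$ in the projective variety $Y_m\cap V$ is the non-vanishing locus of $s_m$, so it is affine. It is also a union of strata of length $m$, hence smooth of pure dimension $m$. Apply Proposition \ref{prop-family} with $T$ a point, and then Lemma \ref{lem-23}.
\end{proof}

Fix a connected component $X^0$ of $X$. Let $\overline X$ be its closure in $X^*$, and put $Y=Y_r\cap X^0$.

\begin{lemma}\label{lem-ci}
The common zero set of $s_{r+1},\dots,s_d$ on $\overline X$ is $Y$.
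\end{lemma}

\begin{proof}
Call this zero set $\overline Y$. It is cut out by $d-r<d$ ample divisors in an irreducible projective variety of dimension $d$. So it is connected \cite[Theorem 2.1]{FL}.

By Lemma \ref{lem-sections}, $Y=\overline Y\cap X^0$ is open in $\overline Y$. It is closed because it is proper. It is non-empty because $Z$ meets $X^0$ and because $Y_r$ meets every connected component of $V$, by Corollary \ref{cor-YV}. Hence $Y=\overline Y$.
\end{proof}

\begin{prop}\label{prop-YX}
The inclusion $Y_r\subset X$ is $r$-connected.
\end{prop}

\begin{proof}
It suffices to treat $Y\subset X^0$. Let $j\colon X^0\to\overline X$ be the inclusion, and let $L$ be a sheaf on $X^0$ as in (C1). For an affine open $U\subset\overline X$, the group $H^i_c(U,Rj_*L)$ is dual to $H^{2d-i}(U,j_!L^\vee)$. By Artin's theorem, it vanishes for $i<d$.

By Lemma \ref{lem-ci}, $\overline X\setminus Y$ is a union of $d-r$ affine open subsets. Induction with the Mayer--Vietoris sequence gives
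\[
H^i_c(\overline X\setminus Y,Rj_*L)=0\qquad\text{for } i<d-(d-r-1)=r+1.
\]
We have $H^i(\overline X,Rj_*L)=H^i(X^0,L)$ and $(Rj_*L)|_Y=L|_Y$. This proves (C1).

Suppose that $r\geq2$. By \S\ref{sec-conn}, it remains to extend a given finite \'etale cover $E\to Y$ to $X^0$. Replace $s_{r+1},\dots,s_d$ by powers, and choose $r+1$ further sections with no common zero on $Y$. Together these define a finite morphism $\varphi\colon\overline X\to\BP^d$. Set-theoretically, $Y=\varphi^{-1}(P)$ for a linear subspace $P$ of dimension $r$. The open set $\BP^d\setminus\varphi(\overline X\setminus X^0)$ contains $P$, and $\varphi$ is flat over it because $X^0$ is smooth.

The cover $E$ extends uniquely to the formal completion of $X^0$ along $Y$. The direct image of its structure sheaf is a vector bundle on the formal completion of $\BP^d$ along $P$, and is an algebra over the completion of $\varphi_*\CO_{\overline X}$.

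Since $\dim P\geq2$, the pair $(\BP^d,P)$ satisfies the effective Lefschetz condition \cite[IV, 1.5]{Har}. That is, vector bundles on the formal completion, and morphisms between them, come from a Zariski neighborhood of $P$, uniquely up to shrinking it. We obtain an open set $U\supset P$ with $\varphi^{-1}(U)\subset X^0$, and a finite $\varphi^{-1}(U)$-scheme that extends $E$ and is \'etale over $Y$. After shrinking $U$, it is \'etale everywhere.

The closed set $\BP^d\setminus U$ misses $P$, so its codimension is at least $r+1$. The same bound holds for $X^0\setminus\varphi^{-1}(U)$ in $X^0$. By purity of the branch locus, the cover extends to $X^0$.
\end{proof}

\begin{thm}\label{thm-main}
For every $X$ as in \S\ref{sub-main}, the inclusion $Z\subset X$ is $r$-connected.
\end{thm}

\begin{proof}
We have already treated the cases where $X$ is proper or $r=0$. Otherwise, consider the chain $Y_r\subset Z\subset V\subset X$ from \eqref{eq-incl}. By Corollary \ref{cor-YV}, Proposition \ref{prop-YX} and Lemma \ref{lem-23}, the inclusion $V\subset X$ is $r$-connected. By Theorem \ref{thm-proper} and Proposition \ref{prop-dim}, so is $Z\subset V$. Apply Lemma \ref{lem-23} once more.
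\end{proof}

\section{Optimality in the Siegel case}\label{sec-sharp}

In this section, $g\geq2$ and $r=\lfloor g/2\rfloor$.

\subsection{Uniformization}
Fix a point of $\CS_{g,n}$ whose abelian variety $A_*$ is superspecial. Let $I$ be the $\BQ$-group of self-quasi-isogenies of $A_*$ that preserve the polarization exactly. It is an inner form of $\Sp_{2g}$, compact at infinity and of $\BQ_p$-rank $r$. Let $\sB$ be the Bruhat--Tits building of $I(\BQ_p)$, a contractible simplicial complex of dimension $r$.

Let $\Gamma\subset I(\BQ)$ be the group of elements that are integral and congruent to $1$ modulo $n$ at all primes other than $p$. It is a cocompact lattice in $I(\BQ_p)$. We take $n$ so large that every nontrivial element of $\Gamma$ moves every vertex of $\sB$ by combinatorial distance at least $3$.

Let $M$ be the reduced Rapoport--Zink space of quasi-isogenies from $A_*[p^\infty]$ that preserve the polarization exactly. By \cite[Theorem 6.30]{RZ}, $M$ is a $\Gamma$-torsor over an open and closed subscheme $\Gamma\backslash M$ of $\CS_{g,n}$.

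Let $(\mathbf N,F)$ be the symplectic isocrystal of $A_*$. Then $M(k)$ is the set of self-dual lattices $\Lambda\subset\mathbf N$ that are stable under $F$ and $pF^{-1}$. The perfection of $M$ is the corresponding closed subspace of the Witt vector affine Grassmannian \cite[\S3.2]{Zhu}. Perfection does not affect \'etale cohomology.

\subsection{A union of flag varieties}
The varieties constructed below are versions of the superspecial Kottwitz--Rapoport strata of G\"ortz--Yu \cite{GY}.

The simplices of $\sB$ are the $F$-stable facets of the building of $\Sp(\mathbf N)$. In other words, they are the self-dual periodic lattice chains $\CL$ in $\mathbf N$ with $F\CL=\CL$. For such a chain, let $\Fl_\CL$ be the space of complete self-dual periodic chains containing $\CL$. This is a closed subspace of the Witt vector affine flag variety of $\Sp(\mathbf N)$. It is the perfection of the flag variety of a connected reductive group over $k$.

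Let $\sF$ be the union of the $\Fl_v$ over all vertices $v$ of $\sB$. An intersection $\Fl_{v_0}\cap\dots\cap\Fl_{v_a}$ is non-empty exactly when the vertices $v_0,\dots,v_a$ span a simplex $\CL$, and it then equals $\Fl_\CL$. So the $\Fl_v$ form a locally finite closed cover of $\sF$ with nerve $\sB$.

\begin{lemma}\label{lem-map}
Sending a complete chain to its self-dual member defines an $I(\BQ_p)$-equivariant morphism from $\sF$ to the perfection of $M$.
\end{lemma}

\begin{proof}
It suffices to check this on $k$-points. Let $\CL$ be an $F$-stable chain and let $\Lambda\in\CL$. The operator $F$ lowers the index of a lattice by $g$, and $\CL$ is totally ordered. Hence $F\Lambda\subsetneq\Lambda$ and $F^2\Lambda=p\Lambda$.

Let $\Lambda_0$ be the self-dual member of a complete chain containing $\CL$. There are consecutive members $\Lambda'\subsetneq\Lambda$ of $\CL$ with $\Lambda'\subset\Lambda_0\subset\Lambda$. Both $F\Lambda_0$ and $pF^{-1}\Lambda_0$ lie in
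\[
F\Lambda=pF^{-1}\Lambda\subset\Lambda'\subset\Lambda_0 .\qedhere
\]
\end{proof}

\begin{thm}\label{thm-sharp}
For all large $n$, the group $H^r(\Gamma,\BQ_\ell)$ is nonzero and injects into the cokernel of $H^r(\CA_{g,n},\BQ_\ell)\to H^r(\CS_{g,n},\BQ_\ell)$.
\end{thm}

\begin{proof}
The quotient $\Gamma\backslash\sF$ has a finite closed cover with nerve $\Gamma\backslash\sB$, whose non-empty intersections are the $\Fl_\CL$. It gives a spectral sequence
\[
E_1^{a,c}=\bigoplus_{\CL\in\Gamma\backslash\sB,\ \dim\CL=a}H^c(\Fl_\CL,\BQ_\ell)\ \Longrightarrow\ H^{a+c}(\Gamma\backslash\sF,\BQ_\ell).
\]
This cover and the morphism $\Gamma\backslash\sF\to\CA_{g,n}$ descend to a finite field. The term $E_1^{a,c}$ is pure of weight $c$, so the sequence degenerates at $E_2$. The $\Fl_\CL$ are connected, and so the edge map identifies
\[
E_2^{r,0}=H^r(\Gamma\backslash\sB,\BQ_\ell)=H^r(\Gamma,\BQ_\ell)
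\]
with the part of weight zero in $H^r(\Gamma\backslash\sF,\BQ_\ell)$.

This edge map is the characteristic map of the $\Gamma$-torsor $\sF\to\Gamma\backslash\sF$. By Lemma \ref{lem-map}, that torsor is pulled back from $M\to\Gamma\backslash M$. Thus the edge map factors through $H^r(\CS_{g,n},\BQ_\ell)$. On the other hand, $\CA_{g,n}$ is smooth, so by Deligne's theorem $H^r(\CA_{g,n},\BQ_\ell)$ has weights at least $r>0$. This proves the injectivity.

By Garland \cite{Ga} and Casselman \cite{Cas}, $H^i(\Gamma,\BQ)=0$ for $0<i<r$. Therefore
\[
\chi(\Gamma)=1+(-1)^r\dim H^r(\Gamma,\BQ).
\]
By Serre \cite[\S3]{Se}, $\chi(\Gamma)$ is a fixed nonzero multiple of the covolume of $\Gamma$, which tends to infinity with $n$. Hence $H^r(\Gamma,\BQ_\ell)\neq0$ for large $n$.
\end{proof}

For $g=2,3$ we have $r=1$, so $\pi_1(\CS_{g,n})\to\pi_1(\CA_{g,n})$ is not an isomorphism for large $n$. This completes the proof of Theorem \ref{intro-siegel}.

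\section{Applications}

\subsection{Comparison with the complex Shimura variety}

\begin{corollary}\label{cor-betti}
Let $X$ be as in \S\ref{sub-main}, let $\ell\neq p$, and let $i<r$. Then
\[
H^i(Z,\BZ_\ell)\simeq H^i(\mathrm{Sh}_K(G,\mathfrak X)(\BC),\BZ_\ell),
\]
and $H^i(Z,\BQ_\ell)$ is pure of weight $i$.
\end{corollary}

\begin{proof}
Theorem \ref{thm-main} gives $H^i(Z,\BZ/\ell^a)\simeq H^i(X,\BZ/\ell^a)$ for all $a$, and we pass to the limit. The integral canonical model has a smooth proper compactification whose boundary is a relative normal crossings divisor \cite{MP}. So its geometric special and generic fibers have the same cohomology. Finally, the weights of $H^i$ are at most $i$ because $Z$ is proper, and at least $i$ because $X$ is smooth.
\end{proof}

\subsection{The stable cohomology of the supersingular locus}

\begin{corollary}\label{cor-stable}
Let $g\geq2$ and $i<\lfloor g/2\rfloor$. Then $H^i(\CS_{g,n},\BZ_\ell)\simeq H^i(\Gamma_g(n),\BZ_\ell)$, and the map
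\[
\BQ_\ell[\lambda_1,\lambda_3,\lambda_5,\dots]\longrightarrow H^*(\CS_{g,n},\BQ_\ell)
\]
is bijective in degree $i$.
\end{corollary}

\begin{proof}
The complex counterpart of $\CA_{g,n}$ is a classifying space for $\Gamma_g(n)$. So the first assertion is Corollary \ref{cor-betti} for one connected component. Borel \cite{Bo} proved that $H^*(\Gamma_g(n),\BQ)$ is the polynomial ring on the odd Chern classes of the Hodge bundle in a stable range. This range includes all degrees at most $g-2$; see also \cite{Ts}. Since $\lfloor g/2\rfloor-1\leq g-2$, the second assertion follows.
\end{proof}

For example, $H^1(\CS_{g,n},\BQ_\ell)=0$ for $g\geq4$, and $H^2(\CS_{g,n},\BQ_\ell)=\BQ_\ell\lambda_1$ for $g\geq6$. These groups are independent of $p$ and $n$, although the number of irreducible components of $\CS_{g,n}$ is unbounded in both.

\end{document}
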